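\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\KK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathfrak D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ww}{\mathfrak w}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Galton boards in every dimension]{Recurrence and transience of Galton boards in every dimension}
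\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a particle falling through a periodic array of convex obstacles in $\Rr^d$ with finite horizon and elastic collisions. Chernov and Dolgopyat proved that in the plane, under constant gravity, the particle keeps coming back to the top. Here we treat every dimension, and every potential for which the speed $c(h)$ at depth $h$ varies slowly. For $d\ge3$ the obstacles are algebraic, for instance balls. We prove that the motion is recurrent if and only if $\int^\infty c(h)^{1-d}\,dh$ diverges, and that otherwise the probability of coming back is asymptotic to a multiple of the tail of this integral. In particular, the Galton board is recurrent in dimension three and transient in all higher dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a Galton board, a particle falls under gravity through a periodic array of convex obstacles. If the collisions are elastic, the particle gains speed as it descends, its flights become straighter, and its downward drift fades. Chernov and Dolgopyat~\cite{CD} proved that in a planar board with finite horizon the typical speed grows like $t^{1/3}$, and that almost every particle nevertheless returns to a bounded depth infinitely often.

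The rescaled depth in their theorem converges to a time-changed Bessel process. In $\Rr^d$, the same computation formally gives a Bessel process of dimension $(d+1)/2$. The physical case $d=3$ is therefore critical, and even a proof of the scaling limit would not decide whether it is recurrent. Markov models, in which the collisions are random, were studied in~\cite{RT,BR}. For the deterministic board with $d\ge3$ we know of no rigorous result. One reason is that the published quantitative theory of dispersing billiards in these dimensions~\cite{BT1} assumes a bound on the complexity of the singularities. This complexity can grow exponentially~\cite{BT2}, and to our knowledge the bound has not been verified for any table (see~\cite[Problem~2]{Sz}).

In this paper, we answer the question `in which dimensions, and for which potentials, does the particle come back?'. We allow any potential depending only on the depth $h$, and write $c(h)$ for the speed at that depth. There are two standing assumptions, stated precisely in Section~\ref{se:maps}. Condition~(H) asks that the horizon be finite and, if $d\ge3$, that the obstacles be algebraic. Condition~(S) asks that the first four derivatives of $\log c$ tend to zero. The array is periodic in the horizontal directions, so the obstacles form layers, which we number downwards.

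\begin{theorem}\label{th:main}
Let $d\ge2$, assume Conditions~(H) and~(S), and let $k_0$ be sufficiently large. Then almost every particle either reaches a layer $\le k_0$ or descends to infinity. Moreover, if $p_k$ is the probability of the first alternative for a particle starting in layer $k$, then
\begin{enumerate}
\item $p_k=1$ for all $k$ if $\int^\infty c(h)^{1-d}\,dh=\infty$,
\item $p_k\sim A\int_k^\infty c(h)^{1-d}\,dh$ as $k\to\infty$, for some $A>0$, if the integral converges.
\end{enumerate}
\end{theorem}

The criterion says that a wire of conductivity $c^{d-1}$ has infinite resistance, in analogy with the theory of reversible random walks~\cite{NW}. For general potentials it appears to be new also in the plane. No complexity bound is assumed, and algebraicity serves only to quote the known theorem that the billiard without force is mixing. For constant gravity we obtain the following.

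\begin{corollary}\label{co:galton}
Under Condition~(H), the Galton board is recurrent if $d\le3$: there is $v_*$ such that the speed of almost every particle drops below $v_*$. It is transient if $d\ge4$: a particle starting in layer $k$ descends to infinity, except with probability $O(k^{-(d-3)/2})$.
\end{corollary}

The strategy has a parallel in the work of Del Magno, Lopes Dias, Duarte and Gaiv\~ao~\cite{DLDG} on polygonal billiards with contracting reflection laws. They view such a billiard as a perturbation of a simpler limit map, prove a growth lemma common to all nearby maps, and use it to let finite-time properties of the limit determine the ergodic structure of each perturbation. Our limit map is the billiard without force, which the board approaches at great depth. Two ingredients differ from those of~\cite{DLDG}. Their growth lemma rests on a generic condition that forbids repeated cuts. We show instead that a grazing collision lowers the number of directions in which later cuts matter. The property they transfer concerns periodic orbits. We transfer Fick's law, which relates the gradient of an invariant function to its flux. The flux is conserved exactly by the board, so a small relative error in Fick's law is harmless. This is what allows us to decide the critical case.

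Several tools are borrowed. Standard pairs are used as in~\cite{CD}, but with densities of bounded variation as in~\cite{GB}. The growth lemma is related in spirit to Tsujii's theorem~\cite{Ts} on piecewise linear maps, which also dispenses with a complexity bound. Our norms are modelled on those of~\cite{DL,DZ}, the perturbation estimates on~\cite{KL}, and the use of twisted operators on~\cite{SV}. Deriving a gradient bound from the limit equation is an idea from homogenization~\cite{AL}.

Section~\ref{se:maps} defines the collision map and its limit, and Section~\ref{se:hyp} describes their action on unstable manifolds. Section~\ref{se:main} contains the precise form of Theorem~\ref{th:main} and an outline of its proof. The preliminary results are proved in Section~\ref{se:prelim}, the theorem in Section~\ref{se:proof}, and the corollary in Section~\ref{se:examples}.

\section{Collision map and Lorentz map}\label{se:maps}

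\subsection{Galton boards}
Put $m=d-1$, and call $h=q_d$ the depth of $q\in\Rr^d$. Let $\mathcal L$ be the lattice generated by a lattice $\mathcal L_0$ of the hyperplane $h=0$ and a vector of depth one. The \emph{obstacles} are pairwise disjoint compact convex bodies with $C^\infty$ boundaries. They form an $\mathcal L$-invariant family, finite modulo $\mathcal L$. We denote by $n(y)$ the outer normal at a boundary point $y$, by $\varrho_y$ the linear reflection in $n(y)^\perp$, and by $\KK=Dn$ the shape operator. We assume that $\KK\ge k_->0$.

\medskip\noindent\textbf{Condition (H).} Every line meets the interior of an obstacle. If $d\ge3$, the boundary of each obstacle is a nonsingular component of the zero set of a polynomial.
\medskip

See~\cite{HZ} for periodic families of balls with bounded free flights, and~\cite{E} for an explicit one in $\Rr^3$.

The particle has unit mass and zero energy in the potential $-c(h)^2/2$, and is reflected specularly by the obstacles.

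\medskip\noindent\textbf{Condition (S).} The function $c$ is smooth and positive for large $h$, and $(\log c)^{(j)}(h)\to0$ as $h\to\infty$ for $j=1,\dots,4$.
\medskip

Let $\Ss$ be the unit sphere of $\Rr^d$, and let $\pi_v$ be the orthogonal projection onto $v^\perp$. When the trajectories are parametrized by arc length, Newton's equation becomes
\begin{equation}\label{eq:motion}
\dot q=v,\qquad \dot v=\pi_vF(q),\qquad F=\nabla\log c,\quad v\in\Ss .
\end{equation}
Assign to each obstacle an integer, its \emph{layer}, in such a way that a translation in $\mathcal L$ adds its depth to the layer.

Only flights that begin or end in a layer $>k_0$ matter for Theorem~\ref{th:main}. We multiply $F$ by a cutoff function of $h$ that leaves these flights unchanged, and redefine $c$ accordingly. Then $F$ is defined on $\Rr^d$, and
\[
\eps:=\|F\|_{C^3}\longrightarrow0\qquad\text{as }k_0\to\infty .
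\]
We write $\eps_l\le\eps$ for the $C^3$ norm of $F$ within a fixed large distance of layer $l$. Thus $\eps_l\to0$ as $l\to\infty$. Constants denoted by $C$ or $C_n$ never depend on $F$ or $k_0$.

\subsection{The collision map}
Let $\widehat M$ be the set of pairs $z=(y,w)$ with $y$ on the boundary of an obstacle and $w\in\Ss$. Put $s(z)=\ip{w,n(y)}$ and $M=\{s>0\}$, and let $\ell(z)$ be the layer of the obstacle containing $y$.

Let $\tau_0$ be the least distance between obstacles. By Condition~(H) and compactness, there is $\tau_1$ such that every segment of length $\tau_1$ penetrates some obstacle by a definite amount. If $\eps$ is small, the same holds for the solutions of~\eqref{eq:motion}. Moreover, a solution that leaves an obstacle does not enter it again within time $\tau_1+1$.

The \emph{collision map} $T\colon M\to M$ sends $z$ to the state just after the next collision, tangencies being ignored. It is a Borel bijection, it is reversible, and $|\ell\circ T-\ell|\le L$ for a constant $L$. It preserves the Liouville measure
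\[
d\nu=c(y_d)^{d-1}\,d\mu,\qquad d\mu=\mathrm{const}\cdot s\,dy\,dw .
\]
We work modulo $\mathcal L_0$, and normalize $\mu$ to be a probability on each $M_l=\{\ell=l\}$. Identifying all the $M_l$ with $M_0$ by translation, we regard a function $\psi$ on $M$ as a sequence $(\psi_l)_{l\in\Zz}$ of functions on $M_0$. We put $\bar\psi_l=\mu(\psi_l)$ and $c_l=c(l)$.

\subsection{The Lorentz map}
For $F=0$ the collision map is denoted by $T_0$ and called the \emph{Lorentz map}. It commutes with $\mathcal L$. We also write $T_0$ for its quotient on $M_0$, on which $\Delta=\ell\circ T_0-\ell$ is well defined. By reversibility, $\mu(\Delta)=0$.

The next theorem is due to Sinai~\cite{Si} for $d=2$. For $d\ge3$ it is due to Sinai and Chernov~\cite{SC}, whose proof was completed for algebraic obstacles in~\cite{BCST}.

\begin{theorem}\label{th:mixing}
Under Condition~(H), the quotient of the Lorentz map by any finite index sublattice of $\mathcal L$ is mixing for the normalized measure $\mu$.
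\end{theorem}

\section{Hyperbolicity}\label{se:hyp}

\subsection{Convex fronts}
A \emph{step} is a pair $z=(y,w)$, $z'=(y',w')$ of points of $\overline M$ on different obstacles such that $y'=y+tw$ with $t>0$, the segment $[y,y']$ avoids the interiors of the obstacles, and $w'=\varrho_{y'}w$. Then $\tau_0\le t\le\tau_1$. The following function will bound the radii of curvature of wave fronts.

\begin{lemma}\label{le:rho}
There is a periodic Lipschitz function $\rho>2\tau_0$ on $\widehat M$ such that every step satisfies
\[
\rho(z')\ge1+\min\Big\{\rho(z)+\tau_1,\ \frac{\tau_0}2+\frac1{2k_-s(z')}\Big\}.
\]
\end{lemma}

\begin{proof}
Fix $N>\tau_1/\tau_0+1$, and call a step shallow if $s(z')\le s_0$. If $s_0$ is small, there are no $N$ shallow steps $(z_i,z_i')$ with $\dist(z_i',z_{i+1})\le s_0$ for all $i<N$. Indeed, their segments would closely follow a segment of length $\tau_1$, and hence enter an obstacle. Define
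\[
\rho(z)=2\tau_0+1+\frac1{2k_-s_0}+(\tau_1+1)\sup\Big\{j-\frac N{s_0}\sum_{i=1}^j\dist(z_i',z_{i+1})\Big\},
\]
where the supremum is over all sequences of $j\ge0$ shallow steps, and $z_{j+1}=z$. Each block of $N$ steps contributes a nonpositive amount, so the supremum lies in $[0,N]$. It is Lipschitz in $z$. If $(z,z')$ is shallow, appending it to a sequence gives $\rho(z')\ge\rho(z)+\tau_1+1$. Otherwise the constant term gives the inequality.
\end{proof}

Consider a front arriving at $y'$ in the direction $w$, with $s=-\ip{w,n(y')}\ge0$, and let $w'=\varrho_{y'}w$. Suppose that its radius of curvature is a symmetric operator $R_->0$ on $w^\perp$. A displacement $u\perp n$ of the collision point changes the incoming and outgoing directions by
\[
b=R_-^{-1}\pi_wu,\qquad b'=\varrho_{y'}b-2\ip{w,\KK u}n+2s\KK u .
\]

\begin{lemma}\label{le:linear}
The map $u\mapsto b'$ is an isomorphism onto $w'^\perp$, also when $s=0$. The operator defined by $R_+b'=\pi_{w'}u$ is symmetric, and
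\[
\ip{R_+b',b'}=\ip{R_-b,b}+2s\ip{\KK u,u},\qquad 0\le R_+\le\min\Big\{\|R_-\|,\frac1{2k_-s}\Big\}.
\]
\end{lemma}

\begin{proof}
For two displacements we have $\ip{u_1,b_2'}=\ip{R_-b_1,b_2}+2s\ip{\KK u_1,u_2}$. If $b'=0$, this gives $b=0$, so $u$ is parallel to $w$. The normal component of $b'$ then gives $\ip{u,\KK u}=0$, and $u=0$. The symmetry and the identity follow. Finally $|R_-b|=|R_+b'|\le|u|$, so
$\ip{R_+b',b'}\ge(\|R_-\|^{-1}+2k_-s)|R_+b'|^2$, which is the upper bound.
\end{proof}

\subsection{Admissible manifolds}
Define $\lambda>1$ by $\lambda^{-12}=1-\tau_0/(2\max\rho)$. The forms
\begin{equation}\label{eq:forms}
u\mapsto\ip{R_+b',b'}+\tfrac{\tau_0}2|b'|^2,\qquad \tfrac{\tau_0}2\le R_-\le\max\rho+\tau_1,
\end{equation}
make up a compact family of positive definite forms. We use constants $\kappa,\sigma,\Gamma^{-1},r,\delta$, which are chosen small in this order. Let $B_r$ be the closed ball of radius $r$ about $0\in\Rr^m$.

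A \emph{chart} is a map $y(x)=\exp_{y_0}(Gx)$ from $B_r$ to the boundary of an obstacle. Here $G$ is linear, and $\|G^{\pm1}\|$ is bounded by a constant so large that every form close to one of~\eqref{eq:forms} is Euclidean in some chart. Once $\delta$ is chosen, we retain a periodic family of charts, finite modulo $\mathcal L$, such that each of these forms is based at a point of $y(B_{\delta/2})$, and is Euclidean up to a factor $\lambda$, for some chart $y$ of the family. For $a\in\Rr^d$, put
\[
\|a\|_x=|Dy(x)^Ta|+\kappa|a| .
\]

\begin{defn}
A \emph{$u$-manifold} is a map $W=(y,w)\colon B_r\to\widehat M$, with $y$ a chart and $w$ of class $C^2$, such that at every point and for all nonzero $b,\xi$:
\begin{enumerate}[(U1)]
\item $Dw$ is invertible onto $w^\perp$, and the operator $R$ given by $R\,Dw=\pi_wDy+\frac{\tau_0}2Dw$ satisfies $\frac{\tau_0}4|b|^2<\ip{Rb,b}<\rho(y,w)|b|^2$;
\item $Q(\xi):=\ip{R\,Dw\,\xi,Dw\,\xi}$ satisfies $\lambda^{-2}|\xi|^2<Q(\xi)<\lambda^2|\xi|^2$;
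\item $\|Dy^TDw-Dw^TDy\|<\sigma$ and $s(y,w)>-\sigma$;
\item $\|D^2w(\xi,\xi)\|_x<\Gamma|\xi|^2$.
\end{enumerate}
If $W$ and $\widetilde W$ have the same chart, we put $\dist(W,\widetilde W)=\max_x\|w(x)-\tilde w(x)\|_x$. Otherwise their distance is infinite.
\end{defn}

The margin $\sigma$ allows one class to serve for all small forces. It also allows a $u$-manifold to extend slightly beyond the grazing collisions.

\subsection{One collision}
The \emph{ray} $x$ of $W$ is the solution $(q,v)(x,t)$ of~\eqref{eq:motion} starting at $W(x)$, continued through the obstacles. For another obstacle $K$, let $g(x)$ be the maximum over $\tau_0/2\le t\le\tau_1+1$ of the signed distance from $q(x,t)$ to $\partial K$, counted positive inside $K$.

\begin{proposition}\label{pr:step}
One can choose $\kappa,\sigma,\Gamma,r$ and constants $C,p_0$ so that for every small $\delta$ there is $\vt_0>0$ with the following property. If $\eps\le\vt_0$ and $W$ is a $u$-manifold, there are obstacles $K_1,\dots,K_p$, $p\le p_0$, with functions $g_1,\dots,g_p$ as above, such that:
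\begin{enumerate}
\item The first other obstacle entered by the ray $x\in B_\delta$ is $K_i$, where $i$ is the first index with $g_i(x)>0$. We have $g_p>0$ on $B_\delta$. For $i<p$ there is a unit vector $e_i$ with $\big|\nabla g_i/|\nabla g_i|-e_i\big|\le C\delta$ on $B_\delta$.
\item For each $i$ there are finitely many $u$-manifolds $W_\alpha=(y_\alpha,w_\alpha)$, $\alpha\in\cA_i$, on $K_i$, and $C^2$ maps $\Psi_\alpha\colon B_r\to B_r$. Write $s_\alpha=s\circ W_\alpha$. The ray $x\in B_\delta$ enters $K_i$ at $y_\alpha(x')$ if and only if $s_\alpha(x')>0$ and $\Psi_\alpha(x')=x$. It is then reflected to $W_\alpha(x')$.
\item There are smooth $\chi_\alpha\ge0$ on $\partial K_i$, supported in $y_\alpha(B_\delta)$, with $\sum|\nabla\chi_\alpha|\le C/\delta$, and with $\sum\chi_\alpha=1$ at the points where the rays $x\in B_\delta$ enter $K_i$.
\item We have $\|D^2\Psi_\alpha\|\le C$ and $C^{-1}|s_\alpha|\le|\det D\Psi_\alpha|\le C|s_\alpha|$. There is a linear map $A_\alpha$ with $\|A_\alpha\|\le\lambda^{-1}$ and $\|D\Psi_\alpha-A_\alpha\|\le C\sqrt\delta$ on $B_\delta$. If $i<p$, the range of $A_\alpha$ is orthogonal to $e_i$.
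\item If $\dist(W,\widetilde W)\le\vt_0$ and $\|\widetilde F\|_{C^3}\le\vt_0$, then (1)--(4) hold for $\widetilde W$ and the force $\widetilde F$ with the same $K_i,e_i,y_\alpha,\chi_\alpha,A_\alpha$. Moreover,
\[
\dist(W_\alpha,\widetilde W_\alpha)\le\lambda^{-1}\dist(W,\widetilde W)+C\|F-\widetilde F\|_{C^3},
\]
where the last norm is taken in a neighbourhood of the rays.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The reflected manifold.} For $F=0$ we have $\pi_wD_xq=(R+t-\tau_0/2)Dw$. So for small $F$, the differential of $(x,t)\mapsto q$ is uniformly invertible when $\tau_0/2\le t\le\tau_1+1$. If a ray meets the image of a chart $y'$ of another obstacle, we can therefore solve locally
\begin{equation}\label{eq:graph}
q(\Psi(x'),t(x'))=y'(x'),\qquad w'(x')=\varrho_{y'(x')}\,v(\Psi(x'),t(x')).
\end{equation}
The maps $\Psi,w'$ are $C^2$ even if the ray is tangent. Since $\partial_tq=v$, the Jacobian $|\det D\Psi|$ is comparable to $|\ip{v,n}|=|s(y',w')|$. Let $N\colon w^\perp\to w'^\perp$ be the derivative of $w'(x')$ with respect to the value of $w$ at $\Psi(x')$. The operators $D\Psi$, $Dw'$ and $N$ depend continuously on $F$ and on the $1$-jets of $W$ and $y'$.

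\emph{Exact configurations.} Suppose first that $F=0$, that the two phase points form a step, and that (U1)--(U3) hold with $\sigma=0$ and weak inequalities. Then $R$ is symmetric. Lemmas~\ref{le:rho} and~\ref{le:linear}, with $R_-=R+t-\tau_0/2$, give
\[
\tau_0/2\le R'\le\rho(y',w')-1,\qquad Q(D\Psi\,\xi)\le Q'(\xi)-\tfrac{\tau_0}2|Dw'\xi|^2\le\lambda^{-12}Q'(\xi).
\]
For $a\in w^\perp$ we have $Na=\varrho_{y'}(Dw\,\xi_0+a)$, where $\pi_wDy\,\xi_0+t(Dw\,\xi_0+a)=0$. The symmetry of $Dy^TDw$ yields
\[
\ip{\varrho_{y'}Na,\ \pi_wDy\,\xi+tDw\,\xi}=\ip{a,Dy\,\xi}\qquad\text{for all }\xi .
\]
It follows that $|Na|\le C|Dy^Ta|$ and, taking $\xi$ in the range of $D\Psi$, that $Dy'^TNa=D\Psi^TDy^Ta$. If $Q'$ satisfies (U2), then $\|D\Psi\|\le\lambda^{-4}$. For small $\kappa$ we obtain $\|Na\|_{x'}\le\lambda^{-3}\|a\|_x$.

\emph{Nearby configurations.} Suppose now that $\sigma$, $r$ and $\eps$ are small, that $s(y',w')\ge-Cr$, and that the ray penetrates the obstacles between its endpoints by at most $Cr$. By compactness, the configuration is close to an exact one. Hence $(y',w')$ satisfies (U1) with a uniform margin, and wherever $Q'$ satisfies (U2),
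\begin{equation}\label{eq:contr}
\|D\Psi\|\le\lambda^{-3},\qquad\|Na\|_{x'}\le\lambda^{-2}\|a\|_x .
\end{equation}
Differentiating~\eqref{eq:graph} twice gives $D^2w'=N\pi_wD^2w(D\Psi\,\cdot,D\Psi\,\cdot)+O(1)$, with an error independent of $\Gamma$. So (U4) is preserved with a margin if $\Gamma$ is large. For $F=0$ we have $\ip{w',dy'}=\Psi^*\ip{w,dy}+dt$. Taking exterior derivatives, we see that the skew form in (U3) is pulled back by $\Psi$. For general $F$ its new norm is thus at most $\lambda^{-6}\sigma+C\eps$, and (U3) is preserved if $r,\eps\ll\sigma$.

\emph{The list of obstacles.} The rays $x\in B_{2\delta}$ stay within $C\delta$ of each other, so they meet the obstacles in a consistent order. List the other obstacles met by at least one of them, stopping at the first one whose interior is met by all. Their number is bounded in terms of $\tau_1/\tau_0$.

Where $|g_i|$ is small, the maximum defining it is nondegenerate, because $\eps\ll k_-$. There $g_i$ is $C^2$, and $\nabla g_i=-D_xq^Tn$ with $n\perp\partial_tq$. Hence
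\begin{equation}\label{eq:g}
C^{-1}\le|\nabla g_i|\le C\quad\text{where }|g_i|\le C^{-1}.
\end{equation}
For the same reason, the value of $s$ after entering $K_i$ is comparable to $\sqrt{g_i}$, and two rays at distance $\vt$ that both enter $K_i$ do so at points $C\sqrt\vt$ apart. For $i<p$, the function $g_i$ vanishes at some $x_i\in B_{2\delta}$. Taking for $e_i$ the direction of $\nabla g_i(x_i)$ proves~(1). Put $x_p=0$, and let $y_i^*$ be the point where the ray $x_i$ first meets $K_i$.

\emph{The charts.} Take a partition of unity at a scale comparable to $\delta$ on a $C\sqrt\delta$-neighbourhood of $y_i^*$. For each element $\chi_\alpha$, choose a chart $y_\alpha$ as in~(3) in which $Q'$ is Euclidean up to a factor $\lambda$ at a point of $B_{\delta/2}$. Since $Q'$ varies by $O(\Gamma r)$, it satisfies (U2) on $B_r$ if $r$ is small. We have $|\Psi_\alpha(0)|\le C\sqrt\delta\ll r$. By~\eqref{eq:contr}, the solution of~\eqref{eq:graph} continues along the radii of $B_r$ without leaving $B_r$. It is unique, because $q$ is injective on the product of $B_r$ with a time interval of length $O(r)$. This proves (2) and~(3).

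Let $A_\alpha$ be the value of $D\Psi_\alpha$ at $y_\alpha^{-1}(y_i^*)$. If $i<p$, the function $g_i\circ\Psi_\alpha$ is nonnegative and vanishes at that point. So $A_\alpha^Te_i=0$, and~(4) follows.

\emph{Perturbation.} By~\eqref{eq:g}, on $B_\delta$ we have $g_p\ge\delta/C$, and $g\le-\delta/C$ for each unlisted obstacle that the rays pass before $K_p$. Let $\vt=\dist(W,\widetilde W)$. By (U4) and interpolation, $w$ and $\tilde w$ are $C\sqrt\vt$-close in $C^1$. All the estimates above therefore persist if $\vt_0\ll\delta^2$. Finally, expanding~\eqref{eq:graph} gives
\[
\tilde w_\alpha-w_\alpha=N\pi_w(\tilde w-w)\circ\Psi_\alpha+O(\vt^{3/2})+O(\|F-\widetilde F\|_{C^3}),
\]
and~(5) follows from~\eqref{eq:contr}.
\end{proof}

\section{Main results}\label{se:main}

\subsection{The criterion}
Given $k_0$, let $p_k$ be the $\nu$-proportion of the points of $M_k$ whose forward orbit meets $\{\ell\le k_0\}$. Define the \emph{escape flux} and the \emph{diffusion coefficient} by
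\begin{gather*}
J_*=\nu\{z:\ell(z)\le k_0,\ \ell(T^nz)>k_0\text{ for all }n\ge1\},\\
\DD=\lim_{n\to\infty}\frac1{2n}\int_{M_0}(\ell\circ T_0^n-\ell)^2\,d\mu .
\end{gather*}
We will see that the limit exists and is positive. The following is the precise form of Theorem~\ref{th:main}.

\begin{theorem}\label{th:main2}
Assume Conditions~(H) and~(S). For every sufficiently large $k_0$:
\begin{enumerate}
\item for almost every $z$, either $\ell(T^nz)\le k_0$ for some $n\ge0$, or $\ell(T^nz)\to\infty$;
\item if $\int^\infty c^{1-d}=\infty$, then $p_k=1$ for all $k$;
\item if $\int^\infty c^{1-d}<\infty$, then $J_*>0$ and $p_k\sim(J_*/\DD)\int_k^\infty c^{1-d}$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof of Theorem~\ref{th:main2}}

\subsubsection{Growth lemma}
We follow densities on $u$-manifolds, and bound the total variation of their images uniformly in time and in $F$ (Proposition~\ref{pr:growth}). A tangency splits a density in two. The part that misses the obstacle has essentially no more variation than the whole. The part that hits it has no jump at the cut, and becomes almost constant in one more direction. Splitting therefore costs only a polynomial factor, which the expansion absorbs.

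\subsubsection{Norms}
Testing functions against these densities gives a weak and a strong norm. All collision maps satisfy the same Lasota--Yorke inequality, and they are close to the Lorentz map as operators from the strong norm to the weak one (Proposition~\ref{pr:LY}).

\subsubsection{Fick's law for the Lorentz map}
From Theorem~\ref{th:mixing} we deduce that $\DD(\bar\psi_{l+1}-\bar\psi_l)$ equals the flux of $\psi$, up to an error controlled by $\psi-\psi\circ T_0$ near layer $l$ (Proposition~\ref{pr:fick}).

\subsubsection{Final part of the proof}
We apply this to the indicator of the orbits that do not come back. It is invariant under $T$ below layer $k_0$, so its flux is constant and the error is small compared with its own oscillation. We obtain $\bar\psi_{l+1}-\bar\psi_l\sim J_*c_l^{1-d}/\DD$ if $J_*>0$ (Proposition~\ref{pr:osc}), and $\psi=0$ if $J_*=0$ (Lemma~\ref{le:zero}). The criterion follows by summing over $l$.

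\section{Preliminary results}\label{se:prelim}

\subsection{Growth lemma}
A \emph{density} is a function $f\ge0$ of bounded variation on $\Rr^m$ that vanishes outside $B_\delta$. Let $V(f)=|Df|(\Rr^m)$. For a subspace $E\subset\Rr^m$, let $V_E(f)$ be the total mass of the orthogonal projection of $Df$ onto $E$. On almost every line in a given direction, $f$ is bounded by its variation along that line. This gives $\|f\|_1\le V(f)$ and, by~\eqref{eq:g},
\begin{equation}\label{eq:slab}
\int_{\{|g_i|<t\}}f\le CtV(f)\qquad(t>0).
\end{equation}

With the notation of Proposition~\ref{pr:step}, put
\[
P_\alpha f=(\chi_\alpha\circ y_\alpha)\,(f\circ\Psi_\alpha)\,|\det D\Psi_\alpha|\,1_{\{s_\alpha>0\}} .
\]
Starting from $f_0=f$, the $i$th \emph{splitting} replaces $f_{i-1}$ by $f_i=f_{i-1}1_{\{g_i\le0\}}$ and by the densities $f_\alpha=P_\alpha f_{i-1}$, $\alpha\in\cA_i$. It preserves the total mass, and $f_p=0$. We call the $(W_\alpha,f_\alpha)$ the \emph{children} of $(W,f)$. Iterating, we obtain the descendants of generation $n$. We denote the sum of their variations by $V^{(n)}(f)$.

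\begin{lemma}\label{le:split}
Let $f$ be a density.
\begin{enumerate}
\item If $E$ and $E_\alpha$, $\alpha\in\cA_i$, are subspaces with $A_\alpha E_\alpha\subset E$, then
\[
\sum_{\alpha\in\cA_i}V_{E_\alpha}(P_\alpha f)\le V_E(f)+\mathcal E,\qquad
\sum_{\alpha\in\cA_i}V(P_\alpha f)\le\lambda^{-1}|Df|(g_i>0)+\mathcal E,
\]
where $\mathcal E=C\sqrt\delta\,V(f)+C\delta^{-1}\|f\|_1$.
\item Let $i<p$, and let $I$ be the integral over $\{g_i=0\}$ of the trace of $f$ from the side $g_i<0$. For every unit vector $e$,
\[
(\ip{e,e_i}-C\delta)\,I\le|\partial_ef|(g_i\ge0).
\]
In particular $V(f1_{\{g_i\le0\}})=|Df|(g_i<0)+I\le(1+C\delta)V(f)$.
\end{enumerate}
The constant $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
On $\{s_\alpha>0\}$ the map $\Psi_\alpha$ is a diffeomorphism. We differentiate the three factors of $P_\alpha f$ there and change variables. The factor $f\circ\Psi_\alpha$ contributes the measure $D\Psi_\alpha^TDf$, weighted by $\chi_\alpha$. Replacing $D\Psi_\alpha$ by $A_\alpha$ gives the main terms, with an error $C\sqrt\delta\,V(f)$. The factors $\chi_\alpha$ contribute $C\delta^{-1}\|f\|_1$.

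The Jacobians contribute $C\int_{\{g_i>0\}}f/s$, where $s$ is evaluated at the collision. Since $s^2$ is comparable to $g_i$, inequality~\eqref{eq:slab} gives $\int_{\{0<s<t\}}f\le Ct^2V(f)$. Summing over dyadic values $t\le\sqrt\delta$ bounds this contribution by $C\sqrt\delta\,V(f)+C\delta^{-1/2}\|f\|_1$.

It remains to see that $\{s_\alpha=0\}$ contributes nothing. Multiply $P_\alpha f$ by a cutoff function of $s_\alpha$ that vanishes for $s_\alpha\le t/2$ and equals one for $s_\alpha\ge t$. The additional variation is at most $Ct^{-1}\cdot t^2V(f)$. Letting $t\to0$ proves~(1), by lower semicontinuity.

In~(2) we may assume that $\ip{e,e_i}>C\delta$. A line with direction $e$ then crosses $\{g_i=0\}\cap B_\delta$ at most once. The trace at the crossing is at most the variation of $f$ on the closed half-line that follows it. Integrating over these lines proves the inequality. The last claim is the case $e=e_i$.
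\end{proof}

\begin{proposition}\label{pr:growth}
If $\delta$ is small, there are $C>0$ and $\theta<1$ such that
\[
V^{(n)}(f)\le C\theta^nV(f)+C\|f\|_1
\]
for all $n$, $W$ and $f$, whenever $\eps\le\vt_0$. This holds for every choice of children satisfying (1)--(4) of Proposition~\ref{pr:step}.
\end{proposition}

\begin{proof}
Consider a density $f$ at any stage of the splitting process. Suppose that it has $n$ collisions to go, and that every branch needs at most $k$ more splittings. Let $\Phi(f)$ be the total variation of the final densities that it produces. Put $N_j(k)=\sum_{i<j}\binom ki$, so that $N_0=0$ and $N_j(k)=N_j(k-1)+N_{j-1}(k-1)$.

\emph{Claim.} For all $k\ge0$ and $\eta>0$ there is $b$ such that for all small $\delta$, some $b'=b'(\delta)$, and every subspace $E$ of codimension $j$,
\begin{equation}\label{eq:claim}
\Phi(f)\le\big(N_j(k)\lambda^{-n}+\eta\big)V(f)+b\,V_E(f)+b'\|f\|_1 .
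\end{equation}

If $n=0$, then $\Phi(f)=V(f)$ and~\eqref{eq:claim} holds for any $b\ge1$. This covers $k=0$. Let $b_0$ be the constant for $k-1$ and $\eta/3$, and let $0<\gamma<1/2$ and $\delta\ll\gamma$. Perform the next splitting, say the $i$th one. Write $f^-=f1_{\{g_i\le0\}}$, $V=V(f)$ and $V_E=V_E(f)$. The density $f^-$ has $n$ collisions to go, and each $P_\alpha f$ has $n-1$.

\emph{Case 1: $i=p$, or $\ip{e,e_i}\ge\gamma$ for some unit vector $e\in E$.} Then $f^-=0$ or $I\le2V_E/\gamma$. In both situations,
\[
V(f^-)\le|Df|(g_i<0)+2V_E/\gamma,\qquad V_E(f^-)\le(1+2/\gamma)V_E .
\]
Choose $E_\alpha\subset A_\alpha^{-1}E$ of codimension $j$. Apply the induction hypothesis to $(f^-,E)$ and to the $(P_\alpha f,E_\alpha)$. Since $|Df|(g_i<0)+|Df|(g_i>0)\le V$, Lemma~\ref{le:split} gives
\[
\Phi(f)\le\Big(N_j(k-1)\lambda^{-n}+\frac\eta3\Big)V+C_k(1+b_0)\big(\sqrt\delta\,V+V_E/\gamma\big)+b'\|f\|_1 .
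\]

\emph{Case 2: $i<p$, and $|\ip{e,e_i}|<\gamma$ for all unit vectors $e\in E$.} Then $j\ge1$. The normal to the cut is almost orthogonal to $E$, so
\[
V(f^-)\le(1+C\delta)V,\qquad V_E(f^-)\le V_E+C\gamma V .
\]
Let $E'$ be the orthogonal projection of $E$ onto $e_i^\perp$. It has codimension $j-1$ in $e_i^\perp$, and $V_{E'}(f)\le2V_E+2\gamma V$. Since $A_\alpha$ takes values in $e_i^\perp$, the subspace $A_\alpha^{-1}E'$ contains a subspace $E_\alpha$ of codimension $j-1$ in $\Rr^m$. Apply the induction hypothesis to $(f^-,E)$ and to the $(P_\alpha f,E_\alpha)$. Lemma~\ref{le:split} and the recursion for $N_j$ give
\[
\Phi(f)\le\Big(N_j(k)\lambda^{-n}+\frac{2\eta}3\Big)V+C_k(1+b_0)\big((\gamma+\sqrt\delta)V+V_E\big)+b'\|f\|_1 .
\]
Choosing first $\gamma$ and then $\delta$ small proves the claim in both cases.

Now take $E=\{0\}$, $k=p_0n$ and $\eta=1/4$. As $N_m(k)\le(k+1)^{m-1}$, there is $n_1$ with $N_m(p_0n_1)\lambda^{-n_1}\le1/4$. For small $\delta$ we get $V^{(n_1)}(f)\le\frac12V(f)+b'\|f\|_1$. Iterating this inequality, and using the conservation of mass, completes the proof.
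\end{proof}

We now fix $\delta$, the charts and $\vt_0$. From here on constants may depend on them, and $\eps\ll\vt_0$.

\begin{lemma}\label{le:match}
In Proposition~\ref{pr:step}(5), let $\vt=\dist(W,\widetilde W)+\|F-\widetilde F\|_{C^3}$. The children of $(W,f)$ and $(\widetilde W,f)$ satisfy $\sum_\alpha\|f_\alpha-\tilde f_\alpha\|_1\le C\vt^{1/4}V(f)$.

If $F=\widetilde F$, the descendants of generation $n$ can be matched so that the same bound holds, with $C$ independent of $n$, and $\dist(W_\alpha,\widetilde W_\alpha)\le\lambda^{-n}\vt$.
\end{lemma}

\begin{proof}
We have $|g_i-\tilde g_i|\le C\vt$. By~\eqref{eq:slab}, the two rays $x$ collide with different obstacles only on a set of $f$-mass at most $C\vt V(f)$. Elsewhere their collision points are $C\sqrt\vt$ apart. Hence $|\int\varphi\,(f_\alpha-\tilde f_\alpha)|\le C\sqrt\vt\,\|\varphi\|_{\rm Lip}V(f)$ for every Lipschitz $\varphi$. Both children have variation at most $CV(f)$. Mollifying at scale $t$ gives $\|f_\alpha-\tilde f_\alpha\|_1\le C(t+\sqrt\vt/t)V(f)$, and we take $t=\vt^{1/4}$.

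Passing to the children is linear and does not increase $L^1$ distances. So the error at generation $n$ is at most $C\sum_{j<n}(\lambda^{-j}\vt)^{1/4}V^{(j)}(f)$, and Proposition~\ref{pr:growth} applies.
\end{proof}

\subsection{Norms}
A \emph{standard pair} $(W,f)$ consists of a $u$-manifold and a density that vanishes where $s\circ W\le0$. For a bounded Borel function $\psi$ on $M$, put $\psi[W,f]=\int(\psi\circ W)f\,dx$. The children of a standard pair are standard pairs, and
\[
(\psi\circ T)[W,f]=\sum_\alpha\psi[W_\alpha,f_\alpha].
\]
Let $\beta=1/8$. For $\varphi$ on $M_0$ define
\begin{gather*}
|\varphi|_w=\sup\frac{|\varphi[W,f]|}{V(f)},\qquad
\|\varphi\|_s=\sup\frac{|\varphi[W,f]|}{(V(f)\|f\|_1)^{1/2}},\\
\|\varphi\|_u=\sup_{0<\dist(W,\widetilde W)\le\vt_0}\frac{|\varphi[W,f]-\varphi[\widetilde W,f]|}{\dist(W,\widetilde W)^\beta V(f)},\qquad
\|\varphi\|=\|\varphi\|_s+\|\varphi\|_u ,
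\end{gather*}
where the suprema are over standard pairs with $f\ne0$. Note that $|\varphi|_w\le\|\varphi\|_s\le\sup|\varphi|$, and that Lipschitz functions have finite norm.

Let $(W,f)$ and $(\widetilde W,\tilde f)$ be standard pairs with $\dist(W,\widetilde W)\le\vt_0$, and put $V=V(f)+V(\tilde f)$. Comparing both densities with $\min\{f,\tilde f\}$ gives
\begin{equation}\label{eq:equi}
|\varphi[W,f]-\varphi[\widetilde W,\tilde f]|\le\dist(W,\widetilde W)^\beta V\|\varphi\|_u+C\big(V\|f-\tilde f\|_1\big)^{1/2}\|\varphi\|_s .
\end{equation}

The functions on the set of standard pairs for which the above norm is finite form a Banach space. Let $X$ be the closure in it of the bounded Borel functions of finite norm. The standard pairs in $M_0$ with $V(f)\le1$ form a totally bounded set for the distance of manifolds and the $L^1$ distance of densities. By~\eqref{eq:equi} and the Arzel\`a--Ascoli theorem, the unit ball of $X$ is totally bounded for $|\cdot|_w$.

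For a function $\omega$ on $\Zz^2$ with $|\omega|\le1$, put
\[
U_\omega\psi=\omega(\ell,\ell\circ T)\,\psi\circ T,
\]
and define $U_{0,\omega}$ in the same way using $T_0$. We omit $\omega$ when $\omega=1$.

\begin{proposition}\label{pr:LY}
There is $\theta<1$ such that, with maxima taken over $|i-l|\le nL$,
\begin{enumerate}
\item $|(U_\omega^n\psi)_l|_w\le C\max|\psi_i|_w$ and $\|(U_\omega^n\psi)_l\|\le C\max\|\psi_i\|$;
\item $\|(U_\omega^n\psi)_l\|\le C\theta^n\max\|\psi_i\|+C_n\max|\psi_i|_w$;
\item $|(U_\omega^n\psi-U_{0,\omega}^n\psi)_l|_w\le C_n\max\eps_i^\beta\,\max\|\psi_i\|$;
\item if $\psi(z)$ is a Borel function of the sequence $(\ell(T^jz))_{j\ge0}$, then $\|\psi_l\|\le C\sup|\psi|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We suppress the layers. The number $U_\omega^n\psi[W,f]$ is a sum of the $\psi[W_\alpha,f_\alpha]$ over generation $n$, with coefficients of modulus at most one. The coefficients agree for matched descendants. Proposition~\ref{pr:growth} gives the weak bound. With the Cauchy--Schwarz inequality, it also gives
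\[
|U_\omega^n\psi[W,f]|\le C\|\psi\|_s\big((\theta^nV(f)+\|f\|_1)\|f\|_1\big)^{1/2},
\]
so $\|U_\omega^n\psi\|_s\le C\|\psi\|_s$. Use the last display if $\|f\|_1\le\theta^nV(f)$, and the weak bound otherwise. This yields
\[
\|U_\omega^n\psi\|_s\le C\theta^{n/2}\|\psi\|_s+C\theta^{-n/2}|\psi|_w .
\]
Next, sum~\eqref{eq:equi} over the matched descendants of Lemma~\ref{le:match}. Proposition~\ref{pr:growth} applies to both families, and therefore
\[
\|U_\omega^n\psi\|_u\le C\lambda^{-\beta n}\|\psi\|_u+C\|\psi\|_s .
\]
This proves~(1). Applying the last two inequalities to the two halves of an iterate proves~(2), with a new $\theta$.

For $n=1$, part~(3) follows from~\eqref{eq:equi} and Lemma~\ref{le:match} with $\widetilde W=W$ and $\widetilde F=0$. The general case follows by telescoping.

Finally, the index of a descendant determines the layers it has visited. By Lemma~\ref{le:match}, the distributions of the sequence of layers under $(W,f)$ and $(\widetilde W,f)$ differ in total variation by at most $C\dist(W,\widetilde W)^{1/4}V(f)$. This holds for every finite number of steps, hence for the whole sequence, and it implies~(4).
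\end{proof}

Let $U_j\varphi=1_{\{\Delta=j\}}\,\varphi\circ T_0$ on $M_0$ for $|j|\le L$. To avoid a clash with the operator $U_0$ on sequences, we write these operators as $U_{(j)}$. They are bounded on $X$, and $(U_0\psi)_l=\sum_jU_{(j)}\psi_{l+j}$. The next lemma relates the norms to $\mu$.

\begin{lemma}\label{le:mu}
\begin{enumerate}
\item $|\mu(\phi\varphi)|\le C\|\phi\|_{\rm Lip}|\varphi|_w$ for Lipschitz $\phi$.
\item Let $\varphi_n$ be bounded both uniformly and in $X$. If $\varphi_n\to0$ weakly in $L^2(\mu)$, then $|U_{(j)}\varphi_n|_w\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\Rr^d$ put $w_a(y)=\varrho_y\big((y-a)/|y-a|\big)$. Let $\chi\ge0$ be a smooth nonzero function supported in $(\tau_0/2,\tau_0)$. Polar coordinates about $y$ give
\[
\mu(\phi\varphi)=\mathrm{const}\int da\int(\phi\varphi s^+)(y,w_a(y))\,\chi(|y-a|)\,dy .
\]
By Lemma~\ref{le:linear} with $R_-=|y-a|$, the graph of $w_a$ is a $u$-manifold near each point of the support of the integrand, provided $\Gamma$ was chosen large and $r$ small. A partition of unity writes the inner integral as a combination of boundedly many standard pairs of variation at most $C\|\phi\|_{\rm Lip}$. This proves~(1).

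By~\eqref{eq:equi} and total boundedness, it is enough for~(2) to show that $\varphi_n[W_\alpha,f_\alpha]\to0$ for each child of a standard pair. The cutoff in the proof of Lemma~\ref{le:split} changes $f_\alpha$ by a density of small mass and bounded variation. So we may assume that $s_\alpha$ is bounded away from zero on the support of $f_\alpha$. For $O\in SO(d)$ near the identity, $((y_\alpha,Ow_\alpha),f_\alpha)$ is again a standard pair. Averaging over such $O$ changes $\varphi_n[W_\alpha,f_\alpha]$ by an amount that is small uniformly in $n$. The averaged measure is absolutely continuous with respect to $\mu$, so its integrals of $\varphi_n$ tend to zero.
\end{proof}

\subsection{Spectrum of the Lorentz map}
For $\zeta\in\mathbb C\setminus\{0\}$, put $U(\zeta)=\sum_j\zeta^jU_{(j)}$. Let $\Pi\varphi=\mu(\varphi)1$ and $S_n=\sum_{j<n}\Delta\circ T_0^j$.

\begin{proposition}\label{pr:spectrum}
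\begin{enumerate}
\item $U(1)-\Pi$ has spectral radius less than one on $X$.
\item $I-U(\zeta)$ is invertible on $X$ if $|\zeta|=1$ and $\zeta\ne1$.
\item $\DD$ exists and is positive. The eigenvalue of $U(\zeta)$ that continues the eigenvalue $1$ of $U(1)$ is $\Lambda(\zeta)=1+\DD(\zeta-1)^2+O(|\zeta-1|^3)$.
\item Almost everywhere, $\sup S_n=\infty$ and $\inf S_n=-\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Hennion's theorem~\cite{He} states that an inequality as in Proposition~\ref{pr:LY}(2), together with the total boundedness of the unit ball in the weak norm, bounds the essential spectral radius by $\theta$. It applies to $U(\zeta)$ for $|\zeta|=1$, and these operators are power bounded.

For bounded $\varphi\in X$, Theorem~\ref{th:mixing} and Lemma~\ref{le:mu}(2) give $|U(1)^n\varphi-\Pi\varphi|_w\to0$. By density this holds for all $\varphi\in X$, and~(1) follows.

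Let $Z$ be the set of $\zeta$ on the unit circle for which $\zeta^\Delta\varphi\circ T_0=\varphi$ has a nonzero solution in $L^2(\mu)$. By ergodicity the solutions have constant modulus, so $Z$ is a group. If $\zeta\notin Z$, the averages $n^{-1}\sum_{j<n}U(\zeta)^j\varphi$ tend to zero in $L^2$. By Lemma~\ref{le:mu}(2) and density, they tend to zero in the weak norm for all $\varphi\in X$. So $1$ is not an eigenvalue of $U(\zeta)$, and $I-U(\zeta)$ is invertible. Conversely, if $I-U(\zeta)$ is invertible, the averages tend to zero in $X$. By Lemma~\ref{le:mu}(1), their $L^2$ limit vanishes for Lipschitz $\varphi$, and so $\zeta\notin Z$.

Thus $Z$ is a closed subgroup. If it were nontrivial, it would contain a root of unity $\zeta$ of some order $N\ge2$. Then $\zeta^\ell\varphi$ would be a nonconstant invariant function on the quotient with $N$ layers, contrary to Theorem~\ref{th:mixing}. This proves~(2). It also shows that $\Delta$ is not a measurable coboundary.

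By~(1) and analytic perturbation theory, near $\zeta=1$ we have $\mu(\zeta^{S_n})=\mu(U(\zeta)^n1)=B(\zeta)\Lambda(\zeta)^n$ up to a uniformly exponentially small error, with $B$ analytic and $B(1)=1$. Differentiating gives $\Lambda'(1)=\mu(\Delta)=0$ and $\mu(S_n^2)=n\Lambda''(1)+O(1)$. If $\Lambda''(1)=0$, then $S_n$ is bounded in $L^2$, and $\Delta$ is a coboundary. This proves~(3).

If $Y=\sup_{n\ge0}S_n$ is finite with positive probability, it is finite almost everywhere, and $Y-Y\circ T_0\ge\Delta$. A coboundary that is bounded below is integrable with integral zero. Hence $Y-Y\circ T_0=\Delta$, which is impossible. The same argument applies to $-\Delta$.
\end{proof}

\begin{lemma}\label{le:exit}
For all $L'$ and $\eta>0$ there is $N$ with the following property. Let $k\in\Zz$, and let $\omega$ be the indicator that both layers are $>k$, or that both are $<k$. Then for $|l-k|\le L'$,
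\[
|(U_\omega^N1)_l|_w\le\eta+C_N\max_{|i-l|\le NL}\eps_i^\beta .
\]
\end{lemma}

\begin{proof}
The functions $(U_{0,\omega}^N1)_l$ depend on $k$ and $l$ only through $l-k$. They are bounded in $X$, and tend to zero almost everywhere by Proposition~\ref{pr:spectrum}(4). By Lemma~\ref{le:mu}(2) they tend to zero in the weak norm. Now apply Proposition~\ref{pr:LY}(3).
\end{proof}

\subsection{Fick's law}
The \emph{flux} of a bounded function $\psi$ into $\{\ell\ge l\}$ is
\[
J_l(\psi)=\int\big(1_{\{\ell\ge l\}}\circ T-1_{\{\ell\ge l\}}\big)\,\psi\circ T\,d\nu .
\]
Define $j_l(\psi)$ in the same way using $T_0$ and $\mu$. By reversibility, both vanish on constants. By invariance of the measures,
\begin{equation}\label{eq:div}
J_l-J_{l+1}=\int_{M_l}(\psi-U\psi)\,d\nu,\qquad j_l-j_{l+1}=\int_{M_l}(\psi-U_0\psi)\,d\mu .
\end{equation}

\begin{proposition}\label{pr:fick}
There are $a>0$ with $\theta_1:=\theta e^{2aL}<1$, and $\phi_*\in X$, with the following property. If $\sup_l\|\psi_l\|<\infty$ and $g=\psi-U_0\psi$, then for all $l$ and $n$,
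\begin{multline*}
|\bar\psi_{l+1}-\bar\psi_l-j_l(\psi)/\DD|+|\psi_l-\bar\psi_l-j_l(\psi)\phi_*|_w\\
\le\sum_ie^{-2a|i-l|}\big(C\theta_1^n\|g_i\|+C_n|g_i|_w\big).
\end{multline*}
\end{proposition}

\begin{proof}
Translation invariant operators on sequences correspond to Laurent series, with $\zeta$ standing for the shift $(\psi_l)\mapsto(\psi_{l+1})$. The operator $U_0$ corresponds to $U(\zeta)$. The flux corresponds to a Laurent polynomial $j(\zeta)$ with values in $X^*$, and~\eqref{eq:div} reads
\begin{equation}\label{eq:symbol}
\mu\circ(I-U(\zeta))=(1-\zeta)j(\zeta).
\end{equation}

By Proposition~\ref{pr:spectrum}, if $a$ is small then $\RR(\zeta)=(I-U(\zeta))^{-1}$ is analytic on the annulus $e^{-2a}\le|\zeta|\le e^{2a}$, except at $\zeta=1$. Near that point it differs by an analytic function from $\Pi(\zeta)/(1-\Lambda(\zeta))$, where $\Pi(\zeta)$ is the eigenprojection. Differentiating $\Pi(\zeta)^2=\Pi(\zeta)$ gives $(I-\Pi)\Pi'(1)=\Pi'(1)\Pi$. Put $\phi_*=\DD^{-1}\Pi'(1)1$. Then the poles cancel in
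\[
H_1(\zeta)=(\zeta-1)\mu\circ\RR(\zeta)+\frac{\mu}{\DD(\zeta-1)},\qquad
H_2(\zeta)=(I-\Pi)\RR(\zeta)+\frac{\phi_*\,\mu}{\zeta-1},
\]
so both are analytic on the whole annulus. By~\eqref{eq:symbol},
\begin{equation}\label{eq:param}
\begin{aligned}
H_1(\zeta)(I-U(\zeta))&=(\zeta-1)\mu-j(\zeta)/\DD,\\
H_2(\zeta)(I-U(\zeta))&=I-\Pi-\phi_*\,j(\zeta).
\end{aligned}
\end{equation}

On the two boundary circles $\RR$ is bounded, and $\RR(\zeta)=\sum_{i<n}U(\zeta)^i+\RR(\zeta)U(\zeta)^n$. By Proposition~\ref{pr:LY}, on these circles
\[
|H_1(\zeta)\varphi|+|H_2(\zeta)\varphi|_w\le C\theta_1^n\|\varphi\|+C_n|\varphi|_w .
\]
By Cauchy's formula, the $i$th Laurent coefficients of $H_1$ and $H_2$ satisfy the same bound multiplied by $e^{-2a|i|}$. They are also summable in operator norm. We may therefore substitute the shift for $\zeta$ in~\eqref{eq:param} and apply the result to $\psi$.
\end{proof}

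\section{Proof of Theorem~\ref{th:main2}}\label{se:proof}

\subsection{Harmonic functions}
Let $k_0<k_1\le\infty$. We call a bounded Borel function $\psi$ \emph{harmonic between $k_0$ and $k_1$} if
\[
\psi_l=0\quad(l\le k_0),\qquad\psi_l=(U\psi)_l\quad(k_0<l<k_1),\qquad\psi_l=1\quad(l\ge k_1),
\]
and $\mm:=\sup_l\|\psi_l\|<\infty$. By~\eqref{eq:div}, the flux $J_l(\psi)$ has the same value for all $k_0<l\le k_1$, namely
\begin{equation}\label{eq:J}
J=\int_{\{\ell\le k_0\}}\psi\circ T\,d\nu .
\end{equation}
We measure the oscillation of $\psi$ by
\[
o_l=\|\psi_l-\bar\psi_l\|+|\bar\psi_{l+1}-\bar\psi_l| .
\]

\begin{proposition}\label{pr:osc}
If $k_0$ is large, every harmonic function satisfies
\begin{equation}\label{eq:osc}
o_l\le C|J|c_l^{1-d}+C\mm\big(e^{-a|l-k_0|}+e^{-a|l-k_1|}\big),
\end{equation}
with $C$ independent of $k_0$, $k_1$ and $\psi$. If $k_1=\infty$ and $J\ne0$, then
\begin{equation}\label{eq:grad}
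\bar\psi_{l+1}-\bar\psi_l\sim\frac J\DD\,c_l^{1-d}\qquad\text{as }l\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
For $\iota>0$ put
\[
\ww_l=|J|c_l^{1-d}+\mm\big(e^{-a|l-k_0|}+e^{-a|l-k_1|}\big)+\iota .
\]
If $\eps$ is small, then $\ww_i\le e^{a|i-l|}\ww_l$. Let $\Omega=\sup o_l/\ww_l$, which is finite. Define $\Omega_w$ in the same way, with the weak norm in place of the strong one in $o_l$.

We first bound $\Omega$ by $\Omega_w$. If $k_0+nL<l<k_1-nL$, then $\psi_l-\bar\psi_l=(U^n(\psi-\bar\psi_l))_l$. For $|i-l|\le nL$ we have $\|\psi_i-\bar\psi_l\|\le Ce^{anL}\Omega\,\ww_l$, and likewise for the weak norm. For the remaining $l$, either $o_l=0$ or $o_l\le C\mm\le C_n\ww_l$. So Proposition~\ref{pr:LY}(2) gives, for every $n$,
\begin{equation}\label{eq:A}
\Omega\le C\theta_1^n\Omega+C_n\Omega_w+C_n .
\end{equation}

Next let $g=\psi-U_0\psi$. Subtracting the constant $\bar\psi_l$ from $\psi$ does not change $g$. Moreover, $g_l=(U\psi-U_0\psi)_l$ for $k_0<l<k_1$. By Proposition~\ref{pr:LY},
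\begin{equation}\label{eq:gl}
\|g_l\|\le C\Omega\,\ww_l\ \text{ for all }l,\qquad|g_l|_w\le C\eps_l^\beta\Omega\,\ww_l\ \text{ for }k_0<l<k_1 .
\end{equation}
Here and below we enlarge the fixed distance in the definition of $\eps_l$.

The fluxes are also unchanged by subtracting $\bar\psi_l$. The flux $J_l(\psi)$ is a signed sum of boundedly many integrals
$\int_{M_i}c^{d-1}\,U\big(1_{M_{i'}}(\psi-\bar\psi_l)\big)\,d\mu$
with $i,i'$ within $L$ of $l$. On these layers, $(c/c_l)^{d-1}=1+O(\eps_l)$ in the Lipschitz norm. Lemma~\ref{le:mu}(1) and Proposition~\ref{pr:LY}(3) give
\begin{equation}\label{eq:jl}
|j_l(\psi)-Jc_l^{1-d}|\le C\eps_l^\beta\Omega\,\ww_l\qquad(k_0<l<k_1).
\end{equation}
Outside this range of $l$, the quantities $g_l$ and $j_l(\psi)$ vanish unless $l$ is within $L$ of $k_0$ or $k_1$. In that case they are bounded by $C\mm\le C\ww_l$. Proposition~\ref{pr:fick} now yields, for every $n'$,
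\begin{equation}\label{eq:B}
\Omega_w\le\big(C\theta_1^{n'}+C_{n'}\eps^\beta\big)\Omega+C_{n'} .
\end{equation}
Insert~\eqref{eq:B} in~\eqref{eq:A}, and choose $n$, then $n'$, and then $k_0$ large. We get $\Omega\le\Omega/2+C$. Letting $\iota\to0$ proves~\eqref{eq:osc}.

Suppose that $k_1=\infty$ and $J\ne0$, and put $\iota=0$. By Condition~(S), $\log c_l=o(l)$, so $\ww_l\sim|J|c_l^{1-d}$. By~\eqref{eq:gl} and~\eqref{eq:jl}, we have $|g_l|_w=o(\ww_l)$ and $j_l(\psi)\sim Jc_l^{1-d}$. Divide the inequality of Proposition~\ref{pr:fick} by $\ww_l$. By dominated convergence, the upper limit of its right side as $l\to\infty$ is at most $C\theta_1^n$. Since $n$ is arbitrary, \eqref{eq:grad} follows.
\end{proof}

\begin{lemma}\label{le:zero}
Let $k_0$ be large, and let $\psi$ be harmonic between $k_0$ and $\infty$. If $J=0$, then $\psi=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\omega$ be the indicator that both layers are $>k_0$. Then $\psi=U_\omega\psi$, and Proposition~\ref{pr:LY}(2) gives $\mm\le C\sup_l|\psi_l|_w$.

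Fix $L'$ and $\eta>0$, and let $N$ be as in Lemma~\ref{le:exit}. The descendants of $(W,f)$ that have stayed in layers $>k_0$ for $N$ steps have total mass $U_\omega^N1[W,f]$. By the Cauchy--Schwarz inequality and Proposition~\ref{pr:growth},
\[
|\psi[W,f]|\le C\mm\big(V(f)\,U_\omega^N1[W,f]\big)^{1/2}.
\]
If $k_0$ is large, it follows that $|\psi_l|_w\le C\sqrt\eta\,\mm$ for $l\le k_0+L'$. For larger $l$, we add the oscillations, which are bounded by~\eqref{eq:osc} with $J=0$. Altogether,
\[
\mm\le C\sup_l|\psi_l|_w\le C\big(\sqrt\eta+e^{-aL'}\big)\mm .
\]
The constant does not depend on $L'$ or $\eta$. Choosing them suitably gives $\mm=0$, and Lemma~\ref{le:mu}(1) completes the proof.
\end{proof}

\subsection{Orbits that do not come back}
Let $\psi^*$ be the indicator of the set of $z$ such that $\ell(T^nz)>k_0$ for all $n\ge0$. By Proposition~\ref{pr:LY}(4), it is harmonic between $k_0$ and $\infty$. By~\eqref{eq:J}, its flux is $J_*$.

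Let $B$ be the set whose measure defines $J_*$. The sets $T^nB$, $n\ge1$, are pairwise disjoint. Hence $\sum_{n\ge1}\nu(B\cap T^{-n}M_l)\le\nu(M_l)<\infty$ for every $l$, and so $\ell(T^nz)\to\infty$ for almost every $z\in B$.

Now let $\psi$ be the indicator of the set where $\psi^*=1$ and $\ell(T^nz)\not\to\infty$. It is harmonic as well, and we have just shown that its flux~\eqref{eq:J} is zero. By Lemma~\ref{le:zero} it vanishes almost everywhere. This proves part~(1) of the theorem.

\subsection{Recurrence}
By Condition~(S), $c(l+t)/c_l\to1$ uniformly for $0\le t\le1$. So the series $\sum c_l^{1-d}$ and the integral $\int^\infty c^{1-d}$ converge together, and in that case their tails are asymptotic.

Suppose that they diverge. If $J_*>0$, then~\eqref{eq:grad} gives $\bar\psi^*_l\to\infty$, which is absurd. Hence $J_*=0$, and $\psi^*=0$ almost everywhere by Lemma~\ref{le:zero}. This proves part~(2).

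\subsection{Transience}
Suppose that the series converges. For finite $k_1$, let $\psi^{k_1}$ be the indicator of the orbits that reach $\{\ell\ge k_1\}$ before $\{\ell\le k_0\}$. It is harmonic between $k_0$ and $k_1$, and $\mm\le C$ by Proposition~\ref{pr:LY}(4). By~\eqref{eq:J}, its flux lies between $0$ and $J_0=\nu\{k_0-L<\ell\le k_0\}$. Summing~\eqref{eq:osc} over $k\le l<k_1-L'$, for $k>k_0$, gives
\[
\bar\psi^{k_1}_k\ge\bar\psi^{k_1}_{k_1-L'}-CJ_0\sum_{l\ge k}c_l^{1-d}-Ce^{-a(k-k_0)}-Ce^{-aL'} .
\]

For fixed $L'$, we claim that $\bar\psi^{k_1}_{k_1-L'}\to1$ as $k_1\to\infty$. Indeed, by Lemmas~\ref{le:exit} and~\ref{le:mu}(1), an orbit starting in layer $k_1-L'$ reaches $\{\ell\ge k_1\}$ within $N$ steps, except with probability $C\eta+o(1)$. For large $k_1$ it cannot reach $\{\ell\le k_0\}$ in that time.

Also, $\psi^{k_1}$ decreases with $k_1$ to a function that is at most $\psi^*$. Letting $k_1$, then $L'$, and then $k$ tend to infinity, we obtain $\bar\psi^*_k\to1$. In particular $\psi^*$ does not vanish almost everywhere, so $J_*>0$ by Lemma~\ref{le:zero}. Summing~\eqref{eq:grad} gives
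\[
1-\bar\psi^*_k\sim\frac{J_*}\DD\sum_{l\ge k}c_l^{1-d}.
\]
On $M_k$, the density of $\nu/\nu(M_k)$ with respect to $\mu$ tends uniformly to one. Hence $p_k\sim1-\bar\psi_k^*$, and part~(3) follows. \qed

\section{Constant gravity and power potentials}\label{se:examples}

\begin{proof}[Proof of Corollary~\ref{co:galton}]
For gravity $\mathsf g>0$ and energy $\mathsf E$, the speed is $c(h)=\sqrt{2(\mathsf E+\mathsf gh)}$, which satisfies Condition~(S). The function $c^{1-d}$ is asymptotic to a multiple of $h^{-(d-1)/2}$, so its integral diverges exactly when $d\le3$. In that case almost every particle reaches a layer $\le k_0$, where the speed is bounded. If $d\ge4$, then $p_k$ is asymptotic to a positive multiple of $k^{-(d-3)/2}$, and almost every particle that does not come back descends to infinity.
\end{proof}

The same computation locates the threshold for other potentials.

\begin{corollary}
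Assume Condition~(H), and suppose that the potential equals $-h^\alpha(\log h)^\gamma$ for large $h$, where $\alpha>0$. The motion is recurrent if $\alpha(d-1)<2$, and transient if $\alpha(d-1)>2$. If $\alpha(d-1)=2$, it is recurrent if and only if $\gamma(d-1)\le2$.
\end{corollary}

\begin{proof}
Condition~(S) holds, and $c^{1-d}$ is a multiple of $\big(h^\alpha(\log h)^\gamma\big)^{-(d-1)/2}$. Apply Theorem~\ref{th:main2}.
\end{proof}

Thus a planar board remains recurrent when the force grows linearly with the depth. In three dimensions, a force growing like $(\log h)^\gamma$ with $\gamma>1$ already makes the board transient.

\end{document}
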